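\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\wh}{\widehat}
\newcommand{\GT}{\widehat{\mathrm{GT}}}
\newcommand{\PaB}{\mathbf{PaB}}
\newcommand{\hPaB}{\widehat{\mathbf{PaB}}}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Mt}{\mathcal M^{\mathrm{tan}}}
\newcommand{\Surf}{\mathcal S}
\newcommand{\bfE}{\mathbf E}
\newcommand{\bfL}{\mathbf L}
\newcommand{\bfK}{\mathbf K}
\newcommand{\bfC}{\mathbf C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\CC}{\mathbb C}
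\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gr}{\mathbf{Gr}}
\newcommand{\Fin}{\mathbf{Fin}}
\newcommand{\Gal}{\mathrm{Gal}_{\mathbb Q}}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\Et}{Et}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\Cons}{Cons}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fun}{Fun}

\title{Grothendieck--Teichm\"uller actions on the \'etale homotopy types of moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the profinite Grothendieck--Teichm\"uller group acts on the full \'etale homotopy types of the moduli stacks of smooth and of stable curves, in every genus, extending the action of the absolute Galois group of $\QQ$. The action is coherently compatible with gluing, so it is an action on the profinite completions of the modular operads of surfaces and of stable curves. In higher genus, such an action was known only on fundamental groups, and it is an open problem whether these determine the homotopy types. We avoid this problem by resolving the moduli stacks by varieties of branched covers of the line, which can be assembled from braid groups.
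\end{abstract}

\tableofcontents

\section{Introduction}

Horel showed in \cite{Hor} that Drinfeld's profinite Grothendieck--Teichm\"uller group $\GT$ is the group of homotopy classes of automorphisms of the profinitely completed little $2$-discs operad. Boavida de Brito, Horel and Robertson \cite{BHR} proved the same for the operad of surfaces of genus zero, and deduced that $\GT$ acts on the completed operad of stable curves of genus zero. Behind these theorems lies an expectation of Grothendieck \cite{Gro} and Drinfeld \cite{Dri} that has no restriction on the genus. The action of the absolute Galois group $\Gal$ on the tower of moduli stacks of curves should be controlled by its lowest levels, and so should extend to $\GT$.

We prove that it extends, at the level of the full \'etale homotopy types. Let $\Mb$ denote the modular operad of stable curves, and $\Surf$ the modular operad of compact oriented surfaces with parametrized boundary. The space $\Surf_{g,n}$ has the homotopy type of the moduli stack $\Mt_{g,n}$ of smooth curves with $n$ marked points and a nonzero tangent vector at each of them. The profinite completions $\Surf^\wedge$ and $\Mb^\wedge$ are modular $\infty$-operads in the homotopy theory of profinite spaces \cite{Qui,BM}.

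\begin{theorem}\label{thm:main}
The group $\GT$ acts on the morphism $\Surf^\wedge\to\Mb^\wedge$ of modular $\infty$-operads in profinite spaces. Moreover, the following holds for $2g-2+n>0$:
\begin{enumerate}[(1)]
\item There is an action on $\M_{g,n}^\wedge$ for which the maps $\Surf_{g,n}^\wedge\to\M_{g,n}^\wedge\to\Mb_{g,n}^\wedge$ and the forgetful map $\M_{g,n+1}^\wedge\to\M_{g,n}^\wedge$ are equivariant.
\item The induced actions on the cohomology of these spaces with coefficients in $\ZZ/m$ are continuous.
\item The induced outer action on $\pi_1\M_{0,n}^\wedge$ is the usual one. In particular, $\GT\to\pi_0\Aut(\Surf^\wedge)$ is injective.
\item Along Ihara's embedding $\Gal\to\GT$, these actions restrict to the Galois actions on the \'etale homotopy types of $\Mt_{g,n}$, $\M_{g,n}$ and $\Mb_{g,n}$. For $\Mb$, this holds for the action on the whole modular $\infty$-operad.
\end{enumerate}
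\end{theorem}

By an action we mean a homotopy coherent action of the underlying discrete group. On the models that we construct, the actions are strict.

The content of the theorem lies above the fundamental group. The complex orbifold $\M_{g,n}$ is a classifying space for the mapping class group $\Gamma_{g,n}$. Its completion, however, is a classifying space for $\wh\Gamma_{g,n}$ precisely when $\Gamma_{g,n}$ is good in the sense of Serre. This is known for $g\leq2$ and is a long-standing open problem for $g\geq3$. An automorphism of $\wh\Gamma_{g,n}$ is therefore not known to act on the cohomology of $\M_{g,n}$. The following consequences of Theorem~\ref{thm:main} do not depend on goodness.

\begin{corollary}\label{cor:main}
Let $2g-2+n>0$.
\begin{enumerate}[(a)]
\item The Galois representations on the rings $H^*(\M_{g,n};\ZZ_\ell)$ and $H^*(\Mb_{g,n};\ZZ_\ell)$ extend to continuous actions of $\GT$ by ring automorphisms. For $\Mb_{g,n}$, these commute with pullback along all gluing maps.
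\item Let $\Gamma'$ and $\Gamma''$ be subgroups of finite index in $\Gamma_{g,n}$, and suppose that an element of $\GT$ takes the conjugacy class of the closure of $\Gamma'$ to that of the closure of $\Gamma''$. Then $(B\Gamma')^\wedge\simeq(B\Gamma'')^\wedge$. In particular, $\Gamma'$ and $\Gamma''$ have isomorphic integral homology groups.
\end{enumerate}
\end{corollary}

The idea of the proof is to equip a curve with a rational function having simple poles. By Riemann--Roch, this is a contractible choice once the set of poles is allowed to vary. The moduli stacks are therefore homotopy colimits of varieties of branched covers of the line. Each of these varieties is stratified by finite covers of configuration spaces, and the operad of parenthesized braids records how its strata fit together. This exhibits a moduli stack as a homotopy colimit of classifying spaces of groups commensurable with products of braid groups. Such groups are good, and profinite completion commutes with homotopy colimits. Hence the completed moduli stacks can be built from the completed braid operad alone, and $\GT$ acts on them by transport of structure.

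We do not prove that mapping class groups are good, and we do not determine all homotopy automorphisms of $\Surf^\wedge$.

\paragraph{Relation to earlier work.}
On fundamental groups, actions of subgroups of $\GT$ in all genera were constructed by Hatcher, Lochak and Schneps \cite{HLS} and by Nakamura and Schneps \cite{NS}. Actions of the whole group are obtained in \cite{Bog}, \cite{LNS} and \cite{COP}. Closest to this paper is the work of Basualdo Bonatto and Robertson \cite{BR}. They construct the modular $\infty$-operad $\Surf^\wedge$ and let the Nakamura--Schneps subgroup act on its tower of homotopy $1$-types, which they identify with $\Surf^\wedge$ in genus at most one. We use none of these actions.

Several ingredients of the proof come from elsewhere. Bianchi \cite{Bia} showed that moduli spaces of surfaces with boundary are homotopy equivalent to Hurwitz spaces in which branch points may collide. Das and Petersen \cite{DP} gave an algebro-geometric account of this using Riemann--Roch. To treat stable curves, closed surfaces and gluing, we vary the poles in the manner of Gaitsgory's theorem on the contractibility of spaces of rational maps \cite{Gai}. Our spaces of nested discs are a model for the configuration category of \cite{BW}, and the comparison to the Galois action follows the point of view of \cite{BGH}.

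\paragraph{Overview of the paper.}
Section~\ref{sec:prelim} fixes conventions on profinite spaces, modular operads and braids. In Section~\ref{sec:resolution} we resolve the moduli stacks by Hurwitz varieties, and in Section~\ref{sec:model} we describe these varieties by simplicial groupoids. Section~\ref{sec:action} constructs the action and proves Theorem~\ref{thm:main} apart from item (4). That item and Corollary~\ref{cor:main} are proved in Section~\ref{sec:galois}.


\section{Preliminaries}\label{sec:prelim}

\subsection{Spaces and profinite spaces}\label{ssec:profinite}

A \emph{profinite space} is a simplicial profinite set. We use Quick's simplicial model structure \cite{Qui}, in the form given in \cite[Example 5.5 and Corollary 6.6]{BM}. Profinite completion $Z\mapsto Z^\wedge$ is left Quillen \cite[Proposition 7.13]{BM}, so it preserves weak equivalences and homotopy colimits. We write $|Z_\bullet|$ for the homotopy colimit of a simplicial object. Bisimplicial profinite sets are Reedy cofibrant \cite[Propositions 6.8 and 6.9]{BM}, so for them this is the diagonal.

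Let $X$ be a variety or a Deligne--Mumford stack of finite type over $\QQ$. We write $\Et(X)$ for the profinite \'etale homotopy type of $X_{\overline\QQ}$, with its action of $\Gal$. The comparison theorem gives a natural equivalence $X(\CC)^\wedge\simeq\Et(X)$ \cite{AM,Car}. In topological statements we write $X$ for $X(\CC)$.

A groupoid $\mathbf G$ with finitely many objects is completed by completing its sets of morphisms. It is \emph{good} if the map of nerves $(N\mathbf G)^\wedge\to N\wh{\mathbf G}$ is a weak equivalence, that is, if its automorphism groups are good. Iterated extensions of finitely generated free groups are good \cite[I.2.6]{Ser}, and goodness is invariant under commensurability \cite[\S3]{GJZ}. So every group commensurable with a finite product of pure braid groups and copies of $\ZZ$ is good.

We need one criterion for weak equivalences. All our topological spaces are separable and metrizable. For a simplicial space $Z_\bullet$ and a pointed space $(S,s)$, the germs at $s$ of maps $S\to Z_k$ form a simplicial set, the \emph{stalk} of $Z_\bullet$ at $(S,s)$. The stalk of an orbifold is the nerve of its groupoid of germs.

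\begin{lemma}\label{lem:stalks}
Consider a map from a simplicial space to a simplicial space or an orbifold. If it is a weak equivalence on all stalks, then it induces a weak equivalence of homotopy types.
\end{lemma}

\begin{proof}
Extend the singular complex functor by homotopy colimits to simplicial presheaves on the site of separable metrizable spaces. The extension sends a simplicial space $Z_\bullet$ to $|Z_\bullet|$. It inverts hypercovers by \cite[\S4]{DI}, and hence all stalkwise weak equivalences by \cite{DHI}. In particular, it sends an orbifold to the homotopy colimit of the \v Cech nerve of an atlas, which is its homotopy type.
\end{proof}

\subsection{Modular operads of curves}

A \emph{stable graph} $G$ is a nonempty finite graph with legs, not necessarily connected. Each vertex $v$ has a genus $g_v$ and a set $F_v$ of flags, with $2g_v-2+|F_v|>0$. A morphism $G\to H$ consists of a set of vertices of $G$, two disjoint sets of edges between these vertices, and an isomorphism between $H$ and the following graph: discard the other vertices, contract the edges in the first set, keep those in the second, and cut all remaining edges into legs. Genera are added under contraction as usual, and a contracted loop raises the genus by one. This defines a category $\Gr$.

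A \emph{modular $\infty$-operad} is a functor $\mathcal O$ from $\Gr$ to an $\infty$-category with finite products, such that $\mathcal O(G)$ is the product of the values of $\mathcal O$ at the vertices of $G$. This is the one-coloured stable form of the Segal description in \cite{HRY,BR}.

The stacks $\Mb(G)=\prod_v\Mb_{g_v,F_v}$ and their gluing maps form a modular $\infty$-operad. We define $\M(G)$ and $\Mt(G)$ by the analogous products. For the surface operad we use the model of Kimura, Stasheff and Voronov \cite{KSV}. A point of $\Surf_{g,n}$ is a stable curve with a nonzero tangent vector at each marked point and, at each node, a ray in the tensor product of the two tangent lines. Gluing two marked points with vectors $\xi$ and $\xi'$ gives a node with the ray through $\xi\otimes\xi'$. As a real oriented blow-up along a normal crossing divisor, $\Surf_{g,n}$ is an orbifold with corners. Its interior is $\Mt_{g,n}$.

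All these orbifolds have CW models with finitely many cells in each dimension, so profinite completion preserves their finite products \cite{Hai}. Thus $\Surf^\wedge$ and $\Mb^\wedge$ are again modular $\infty$-operads.

\subsection{Parenthesized braids}\label{ssec:braids}

For a finite set $I$, the objects of the groupoid $\PaB(I)$ are the parenthesized orderings of $I$, viewed as planar binary trees with leaves $I$. Such a tree stands for the contractible space of real configurations in the given order. The morphisms are homotopy classes of paths in the space of configurations of $I$ in $\CC$. Relabelling, cabling and deletion of strands make $\PaB$ an operad with a single nullary operation.

The group $\GT$ is the profinite group of continuous automorphisms of the completed operad $\hPaB$ that fix all objects \cite{Dri,Fre,Hor}. An element $\sigma$ multiplies the number of half twists of a braid on two strands by a unit $\lambda(\sigma)\in\wh\ZZ^\times$. Let $\ell_{ij}(\gamma)$ be the number of half twists of the strands $i$ and $j$ of a braid $\gamma$. Since $\sigma$ commutes with deletion,
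\begin{equation}\label{eq:link}
\ell_{ij}(\sigma\gamma)=\lambda(\sigma)\,\ell_{ij}(\gamma).
\end{equation}

For a tree $w$, let $\Pi(w)$ be the fibre over $w$ of the functor $\PaB(I\sqcup\{*\})\to\PaB(I)$ that deletes $*$. It is the fundamental groupoid of the complement in $\CC$ of the configuration $w$, on finitely many base points. The corresponding extension of pure braid groups splits, so $\wh\Pi(w)$ is the fibre of the completed functor. If $w=v\circ(u_j)$ is obtained by grafting trees $u_j$ onto the leaves of $v$, then cabling gives functors
\begin{equation}\label{eq:inout}
\Pi(v)\longrightarrow\Pi(w)\longleftarrow\Pi(u_j).
\end{equation}
They describe the outside and the inside of discs drawn around the clusters $u_j$. In particular, we obtain a small circle $\Pi(i)$ around each leaf $i$. Taking for $v$ the tree with one leaf, we obtain the \emph{circle at infinity}. The group $\GT$ acts on each $\wh\Pi(w)$ and commutes with all these functors.

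A \emph{disc system} is a nonempty finite union of round open discs in $\CC$ with disjoint closures. Let $\cD_k$ be the space of chains $U_0\subseteq\dots\subseteq U_k$ of disc systems in which every disc of $U_{i+1}$ contains a disc of $U_i$. These form a simplicial space, where $d_i$ omits $U_i$. Each component of $\cD_k$ is finitely covered by a product of spaces of little discs, so it is aspherical.

The fundamental groupoid of $\cD_k$ has the following model $\bfK_k$. An object is a chain of surjections of finite sets $I_0\to\dots\to I_k\to\{*\}$, with an object of $\PaB$ for each fibre of each map. We identify objects that differ by relabelling. An object stands for a convex set of chains whose centres are real. A morphism consists of compatible bijections and a morphism of $\PaB$ for each fibre. The face $d_0$ forgets the lowest level, and the other faces are given by cabling. Replacing $\PaB$ by $\hPaB$ completes each component of $\bfK_k$, so $\GT$ acts on the simplicial groupoid $\wh\bfK_\bullet$.


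\section{Resolving moduli stacks by Hurwitz varieties}\label{sec:resolution}

In this section we replace the moduli stacks by simplicial varieties of curves with a rational function, compatibly with all morphisms of graphs.

Let $G$ be a stable graph with set of edges $E$. For a point $(C_v)$ of $\Mb(G)$, let $C$ be the nodal curve obtained by gluing the $C_v$ along $E$. We call the nodes of the curves $C_v$ themselves \emph{inner}. Let $C^\circ$ be the complement in $C$ of the nodes and legs.

A finite set $D\subseteq C^\circ$ is \emph{$m$-large} if $|D\cap\Sigma|\geq m|\chi(\Sigma)|$ for every component $\Sigma$ of $C^\circ$, and \emph{large} if it is $5$-large. This condition is unaffected by gluing and cutting. It is open in families, since the Euler characteristic is additive under smoothing of nodes. If $D$ is large and $\Sigma$ has genus $h$ and $p$ punctures, then
\[
|D\cap\Sigma|-2p>2h-2\qquad\text{and}\qquad |D\cap\Sigma|>2h+2 .
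\]
By the first inequality and Riemann--Roch, $H^1(C,\mathcal O(D))=0$. Moreover, a function on the normalization of $C$ with at most simple poles in $D$ can be prescribed to first order at all punctures. By the second inequality, no nontrivial automorphism of $C$ fixes $D$ pointwise.

\begin{definition}
Let $A\subseteq B$ be finite sets over the set of vertices of $G$. Let $P(G;A,B)$ parametrize points of $\Mb(G)$ with an injection $q\colon B\to C^\circ$ over the set of vertices, such that $q(A)$ is large. Let $X(G;A,B)$ parametrize the triples $(C,q,f)$, where $(C,q)\in P(G;A,B)$ and $f\in H^0(C,\mathcal O(q(A)))$ is nonconstant on every irreducible component of $C$.
\end{definition}

The stack $P(G;A,B)$ is open in $\prod_v\Mb_{g_v,F_v\sqcup B_v}$ and has no inertia, so it is a smooth variety over $\QQ$. The variety $X(G;A,B)$ is open in a vector bundle over it, of rank $|A|+\sum_v(1-g_v)-|E|$. Hence it is smooth over $\Mb(G)$, and
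\begin{equation}\label{eq:dim}
\dim X(G;A,B)=\sum_v(2g_v-2+|F_v|)+|A|+|B|-|E|.
\end{equation}
Note that $f$ need not have a pole at every point of $q(A)$. Define
\[
X_k(G)=\coprod_{A_0\hookrightarrow\dots\hookrightarrow A_k}X(G;A_0,A_k),
\]
where the sum runs over chains of injections between finite subsets of $\mathbb N$, over the set of vertices of $G$. This is a simplicial object. The face $d_0$ allows more poles, and $d_k$ forgets points that are not poles. A morphism $G\to H$ restricts all data to the surviving vertices, and then glues or cuts. This makes $X_\bullet$ a functor on $\Gr$, with a natural augmentation $X_\bullet(G)\to\Mb(G)$.

We need three open subobjects. Let $X^\circ_\bullet(G)$ be the locus without inner nodes. Let $X^\ur_\bullet(G)$ be the locus where $f$ is unramified at all flags of $G$ and on both branches of every inner node. Let $X_\bullet^{\tan}(G)$ be their intersection. On $X^\ur_\bullet(G)$, each flag has a tangent vector $\xi$ determined by $df(\xi)=1$.

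Finally, let $X^{\log}_\bullet(G)$ be the real oriented blow-up of $X^\ur_\bullet(G)$ along the normal crossing divisor of curves with an inner node. Its points carry a ray at each inner node. It is levelwise a manifold with corners, with interior $X_\bullet^{\tan}(G)$. Giving a contracted edge the ray through $\xi\otimes\xi'$ makes $X^{\log}_\bullet$ a functor on $\Gr$, and we obtain a commutative square of such functors
\[
\begin{array}{ccc}
X_\bullet^{\log}&\longrightarrow&X_\bullet\\
\downarrow&&\downarrow\\
\Surf&\longrightarrow&\Mb .
\end{array}
\]

\begin{theorem}\label{thm:resolution}
For every stable graph $G$, the augmentations induce weak equivalences
\begin{align*}
|X_\bullet(G)|&\simeq\Mb(G), & |X^\circ_\bullet(G)|&\simeq\M(G),\\
|X^{\tan}_\bullet(G)|&\simeq\Mt(G), & |X^{\log}_\bullet(G)|&\simeq\Surf(G).
\end{align*}
\end{theorem}

We first show that the choice of poles is locally contractible.

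\begin{lemma}\label{lem:poles}
Let $C$ be a germ of a map $(S,s)\to\Mb(G)$. Let $D$ be a finite set of germs of sections of $C^\circ$ with distinct values at $s$. Consider the poset of finite sets $D'\supseteq D$ of germs of sections whose values at $s$ are distinct and form an $m$-large set. This poset is weakly contractible.
\end{lemma}

\begin{proof}
There is a germ of a section through every point of the fibre of $C^\circ$ over $s$. So, given finitely many elements $D'_\alpha$ of the poset, we can choose an $m$-large set $D''$ of germs whose values at $s$ avoid those of $D$ and of all $D'_\alpha$. The inclusions $D'_\alpha\subseteq D'_\alpha\cup D''\supseteq D\cup D''$ contract the given finite subposet inside the whole poset.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:resolution}]
We omit $G$ from the notation. For $m\geq5$, let $X^m_\bullet\subseteq X_\bullet$ be the open locus where $q(A_0)$ is $m$-large. Define $P^m_\bullet$ in the same way from the varieties $P(G;A,B)$. Consider the maps
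\[
X_\bullet\longleftarrow X^m_\bullet\longrightarrow P^m_\bullet\longrightarrow\Mb(G).
\]
The stalks of the three simplicial spaces are nerves of categories, whose morphisms enlarge the set of sections $q$. On stalks, the comma categories under the objects of the target are, for the first and the last map, equivalent to posets as in Lemma~\ref{lem:poles}. For the last map, $D$ is empty. By Quillen's Theorem A and Lemma~\ref{lem:stalks}, both maps induce weak equivalences.

The map $X^m_k\to P^m_k$ is the projection of a vector bundle, with a closed subvariety removed. This subvariety consists of the functions that are constant on some irreducible component $C_i$. Let $\Sigma=C_i\cap C^\circ$. Restriction of functions to $C_i$ is surjective, since values at nodes can be prescribed on the other components. The arithmetic genus of $C_i$ is at most $|\chi(\Sigma)|$. By Riemann--Roch, the removed subvariety therefore has complex codimension at least $m-1$ in each fibre. By general position, $X^m_k\to P^m_k$ is $(m-1)$-connected for every $k$. Hence $|X_\bullet|\to\Mb(G)$ is $(m-1)$-connected. As $m$ is arbitrary, it is a weak equivalence.

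The same argument applies over $\M(G)$. Over $\Mt(G)$, we pull back $P^m_\bullet$ and replace the vector bundle by the affine bundle of functions with $df(\xi)=1$ at all flags. Its fibres are nonempty because functions can be prescribed to first order. Constant functions now have to be removed only at vertices without flags, where the estimate is unchanged. The last statement follows from the third, since an orbifold with corners is weakly equivalent to its interior.
\end{proof}


\section{A combinatorial model for Hurwitz varieties}\label{sec:model}

We now describe the varieties of the previous section in terms of braids. A point $x=(C,q,f)$ of $X(G;A,B)$ determines a finite map $\widetilde C\to\PP^1$ from a nodal curve. To obtain it, attach a copy of $\PP^1$, mapped by the identity, at each point $q(b)$ where $f$ has no pole. We call these copies \emph{tails}. The map is unramified over $\infty$, and its fibre there is labelled by $B$. In families, $\widetilde C\subseteq C\times\PP^1$ is the divisor of the pencil spanned by the sections $1$ and $f$ of $\mathcal O(q(B))$. We recover $x$ from this cover by contracting the tails, which are the only smooth rational components with a single node and no leg.

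The nodes given by the edges of $G$ and by the tails of elements of $B\setminus A$ are present at every point of $X(G;A,B)$. We call them \emph{permanent}. Let $C'$ be obtained from $\widetilde C$ by separating the two branches at each permanent node. These branches and the legs of $G$ are the \emph{marked points} of $C'$. The \emph{special values} of $x$ are the images in $\CC$ of the marked points, nodes and ramification points of $C'$.

The \emph{type} of $x$ consists of the dual graph of $\widetilde C$ with its genera, the positions in it of the flags of $G$ and the elements of $B$, and the local degrees at all legs and branches of nodes. Whether a labelled cover comes from a point of $X(G;A,B)$ depends only on its type.

\begin{definition}\label{def:hurwitz}
A \emph{Hurwitz variety} is an open subvariety $X\subseteq X(G;A,B)$, membership of which depends only on the type. It is \emph{unramified} if it lies in the locus $X^\ur$, and then $X^{\log}$ denotes its real oriented blow-up. A \emph{structure map} between Hurwitz varieties is a map given by a composite of the following operations:
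\begin{enumerate}[(i)]
\item relabelling, or an open inclusion;
\item making a node nonpermanent, by contracting an edge or enlarging $A$ inside $B$;
\item cutting an edge;
\item discarding a connected component of $C$, or an element of $B\setminus A$;
\item forgetting a leg, if there are no inner nodes and the graph remains stable.
\end{enumerate}
A structure map remembers its effect on flags and labels.
\end{definition}

The simplicial varieties of Section~\ref{sec:resolution}, and all maps between them, are made of Hurwitz varieties and structure maps.

By Riemann's existence theorem, a point of $X$ with set of special values $T$ amounts to topological data. These are a finite cover of $\CC\setminus T$ trivialized by $B$ near $\infty$, together with a choice of marked ends and of pairs of ends over $T$. The type must be permitted in $X$, and every point of $T$ must be special. These data form a finite set $H_X(T)$, and as $T$ moves they form a local system. We write $H_X(w)$ for its value at a tree $w$. Next we describe what happens when special values collide.

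\begin{definition}
Let $y\in X$, and let $U$ be a disc system containing the special values of $y$, with at least one in each disc. A \emph{piece} is a connected component of the preimage in $C'$ of a disc of $U$. Suppose that each piece is either
\begin{enumerate}[(a)]
\item a disc with at most one marked point, or
\item an annulus without marked points, possibly pinched to a node.
\end{enumerate}
Let $y_U$ be the cover that agrees with $y$ outside $U$ and is modified inside as follows. A disc is replaced by a disc that is totally ramified over the centre, with its marked point over the centre if it has one. An annulus is replaced by two such discs that meet in a node over the centre. We say that $U$ is \emph{adapted} to $y$ if the condition on pieces holds and $y_U$ is a point of $X$.
\end{definition}

The special values of $y_U$ are the centres of $U$. We record two properties of this definition.

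First, let $(U\subseteq U')\in\cD_1$ with $U$ adapted to $y$. The pieces of $y$ and $y_U$ over $U'$ have the same arithmetic genera, boundary circles and marked points. Hence $U'$ is adapted to $y$ if and only if it is adapted to $y_U$, and then $(y_U)_{U'}=y_{U'}$.

Second, let $\phi$ be a structure map, let $U$ be adapted to $y$, and let $\phi U$ be the union of those discs that contain a special value of $\phi(y)$. Then $\phi U$ is adapted to $\phi(y)$, and $\phi(y)_{\phi U}=\phi(y_U)$. Indeed, operation (ii) joins two marked discs into a pinched annulus without marked points. The other operations at most discard pieces or forget marked points.

\begin{definition}\label{def:E}
Let $X$ be a Hurwitz variety. An object of the groupoid $\bfE_k(X)$ is a pair $(\kappa,x)$. Here $\kappa$ is an object of $\bfK_k$, represented by a real chain $U_\bullet$, and $x$ is a point of $X$ whose special values are the centres of $U_0$ and to which every $U_i$ is adapted. A morphism $(\kappa,x)\to(\kappa',x')$ is a morphism $\gamma\colon\kappa\to\kappa'$ that transports $x$ to $x'$. The simplicial operators are those of $\bfK_\bullet$, except that $d_0$ also replaces $x$ by $x_{U_1}$. A structure map $\phi$ sends $(U_\bullet,x)$ to $(\phi U_\bullet,\phi(x))$, and acts on trees and braids by deleting strands.

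Suppose that $X$ is unramified. The groupoid $\bfL_k(X)$ has the same objects as $\bfE_k(X)$. A morphism is a morphism $\gamma$ of $\bfE_k(X)$ together with an integer $n_\nu$ for each inner node $\nu$ of $x$. Under composition, these integers are transported and added. The face $d_0$ assigns an integer to an inner node $\nu$ of $x_{U_1}$ as follows:
\begin{enumerate}[(a)]
\item If the corresponding annulus of $x$ is pinched, it takes the integer at that node.
\item Otherwise the annulus is a double cover of a disc, branched over two points $i\neq j$, and it takes $\ell_{ij}(\gamma)$.
\end{enumerate}
The other simplicial operators leave the integers unchanged. A structure map keeps the integers of surviving inner nodes and assigns $0$ to contracted edges.
\end{definition}

Cabling preserves the number of half twists between strands in different cables, so $\bfL_\bullet(X)$ satisfies the simplicial identities. The number of special values is bounded on $X$, so both groupoids have finitely many objects.

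\begin{theorem}\label{thm:model}
There are zigzags of weak equivalences
\[
X\simeq|N\bfE_\bullet(X)|\qquad\text{and}\qquad X^{\log}\simeq|N\bfL_\bullet(X)|,
\]
the second for unramified $X$. They are natural for structure maps, and under them $X^{\log}\to X$ corresponds to forgetting the integers $n_\nu$.
\end{theorem}

This rests on a description of the neighbourhoods of a point. Let $x\in X$, and let $U$ be a disc system whose centres are the special values of $x$. Put
\[
W(U,x)=\{y\in X\mid U\text{ is adapted to }y\text{ and }y_U=x\}.
\]
If $X$ is unramified, each inner node $\nu$ of $x$ defines an \emph{angle} $\theta_\nu$ on the preimage $W(U,x)^{\log}\subseteq X^{\log}$. If the corresponding annulus of $y$ is smooth, with branch values $t$ and $t'$, then $\theta_\nu=\arg(t-t')^2$. If it is pinched, then its ray passes through $e^{i\theta_\nu}\xi\otimes\xi'$, where $df(\xi)=df(\xi')=1$.

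\begin{lemma}\label{lem:local}
The sets $W(U,x)$ form a basis of open neighbourhoods of $x$. Moving the special values radially towards the centres of $U$, by a factor $u\in(0,1]$, extends to $u=0$ and contracts $W(U,x)$ onto $x$. This contraction depends continuously on $U$. If $X$ is unramified, the angles are continuous. The contraction then lifts to a deformation retraction of $W(U,x)^{\log}$ onto the torus over $x$, and this lift preserves the angles.
\end{lemma}

\begin{proof}
Assume first that $X=X(G;A,B)$, and let $y\in W(U,x)$. The covers $y$ and $x$ are uniquely identified outside $U$, since both are labelled over $\infty$. Consider a piece of $y$, and translate so that its disc has centre $0$. On each boundary circle of degree $e$, we fix an $e$-th root of $f$ by choosing one for $x$ once and for all.

Extend the piece to a cover of $\PP^1$ that is branched, outside the disc, only over $\infty$. The result is a rational curve, or two rational curves meeting in a node. It has a unique normal form
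\begin{align*}
f&=z^e+a_2z^{e-2}+\dots+a_e &&\text{(unmarked disc)},\\
f&=z^e+a_1z^{e-1}+\dots+a_e &&\text{(disc marked at $z=0$)},\\
f&=z^e+\sum_{j=1}^{e-1}a_jz^{e-j}+c+\sum_{j=1}^{e'-1}a'_jz'^{\,e'-j}+z'^{\,e'} &&\text{(annulus $zz'=r$)},
\end{align*}
in which $z$ and $z'$ are asymptotic to the chosen roots over $\infty$.

Let $V$ be the set of choices of coefficients for all pieces, including the parameters $r$, subject to two conditions: the special values lie in the appropriate discs, and the two branches of each permanent node have the same value. This is an open subset of a vector space. Gluing the normal forms to the fixed cover outside $U$ gives a holomorphic family of covers over $V$. Their source curves arise from that of $x$ by smoothing some nonpermanent nodes. So their only unstable components are the remaining tails, and the largeness condition persists. Contracting the tails in the family \cite{Knu} gives an injective holomorphic map $V\to X$ with image $W(U,x)$.

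The number of coefficients of a piece is the number of its branch points, counted with multiplicity, plus the number of its marked points. By Riemann--Hurwitz,
\[
\dim V=\Big(\sum_v(2g_v-2)+2|A|\Big)+\Big(\sum_v|F_v|+2|B\setminus A|\Big)-\big(|E|+|B\setminus A|\big).
\]
This equals \eqref{eq:dim}, so $V\to X$ is an open embedding.

Replacing $f$ by $uf$ and restoring the normal form multiplies each coefficient by a positive power of $u$. This gives the contraction, and the same formula about a varying centre shows its continuity in $U$. The special values depend continuously and homogeneously on the coefficients, and they all vanish only at the origin. So the sets $W(U,x)$ shrink to $x$ with $U$.

Now let $X$ be any Hurwitz variety. The type does not change along the contraction for $u>0$, and $X$ is open. Hence $X$ contains the whole image of $V$ as soon as it contains $x$.

If $X$ is unramified, the normal form at an inner node is $z+c+z'$, with branch values $c\pm2\sqrt r$. The blow-up replaces $r$ by its polar coordinates, and $\theta_\nu=\arg r$. This proves the remaining statements.
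\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
Let $Y_k\subseteq X\times\cD_k$ be the space of pairs $(y,U_\bullet)$ such that every $U_i$ is adapted to $y$. These form a simplicial space over $X$. A structure map acts by $(y,U_\bullet)\mapsto(\phi(y),\phi U_\bullet)$. This is continuous, because by Lemma~\ref{lem:local} the set of deleted discs is locally constant. For unramified $X$, put $Y^{\log}_k=Y_k\times_XX^{\log}$.

We claim that $|Y_\bullet|\to X$ is a weak equivalence. On stalks, the fibre over a germ $y\colon(S,s)\to X$ is the nerve of the poset of germs of disc systems adapted to $y$. By Lemma~\ref{lem:local}, any constant system of small discs centred at the special values of $y(s)$ belongs to this poset. If the discs are small enough, it lies below any given finite set of elements. The poset is therefore codirected, and Lemma~\ref{lem:stalks} proves the claim. The same argument shows that $|Y^{\log}_\bullet|\to X^{\log}$ is a weak equivalence.

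Next we determine the individual spaces. By Lemma~\ref{lem:local}, $Y_k$ deformation retracts onto the subspace $Y'_k$ where $y=y_{U_0}$. The normal forms show that moving the special values of a point gives a continuous path in $X$. So $Y'_k\to\cD_k$ is the finite covering associated with the local system of Definition~\ref{def:E}. Thus $Y_k$ has aspherical components, and its fundamental groupoid is equivalent to $\bfE_k(X)$. Similarly, $Y_k^{\log}$ retracts onto a torus bundle over $Y'_k$. The angles are coordinates on its fibres, and the monodromy only permutes them. Hence $Y_k^{\log}$ has aspherical components, and its fundamental groupoid is equivalent to $\bfL_k(X)$.

It remains to make these equivalences simplicial and natural. Call a point of $Y^{\log}_k$ \emph{real} if all centres and special values are real and each inner node of $y$ has the ray through $\xi\otimes\xi'$. The simplicial operators and the structure maps preserve real points. Let $\mathbf P_k$ be the groupoid whose objects are real points together with an object of $\bfK_k$ representing their chain, and whose morphisms are homotopy classes of paths in $Y_k^{\log}$. At a real point, the angles of all inner nodes of $y_{U_0}$ vanish. So we have equivalences of groupoids
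\[
\Pi_1(Y_k^{\log})\longleftarrow\mathbf P_k\longrightarrow\bfL_k(X).
\]
The second sends a path to the motion of its discs and the winding numbers of the angles $\theta_\nu$.

These functors commute with the structure maps, since the angle at a contracted edge is constantly zero. They clearly commute with all simplicial operators except possibly $d_0$. For $d_0$, consider an inner node of $y_{U_1}$ that does not come from a node of $y_{U_0}$. Its branch values $t$ and $t'$ stay in two different discs $i$ and $j$ of $U_0$. Moving them linearly to the centres shows that the winding number of $(t-t')^2$ is $\ell_{ij}$, as required in Definition~\ref{def:E}.

This gives the zigzag for $X^{\log}$. Omitting rays and angles gives the zigzag for $X$, and a map between the two.
\end{proof}


\section{The action of \texorpdfstring{$\GT$}{GT}}\label{sec:action}

For a Hurwitz variety $X$, define profinite spaces
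\[
R(X)=|N\wh\bfE_\bullet(X)|\qquad\text{and}\qquad R^{\log}(X)=|N\wh\bfL_\bullet(X)|,
\]
the second when $X$ is unramified. The automorphism groups in $\bfE_k(X)$ and $\bfL_k(X)$ are commensurable with products of pure braid groups and copies of $\ZZ$, so they are good. Since completion preserves homotopy colimits, Theorem~\ref{thm:model} gives natural equivalences
\begin{equation}\label{eq:R}
X^\wedge\simeq R(X)\qquad\text{and}\qquad (X^{\log})^\wedge\simeq R^{\log}(X).
\end{equation}

\begin{proposition}\label{prop:action}
The group $\GT$ acts continuously on the simplicial profinite groupoids $\wh\bfE_\bullet(X)$ and $\wh\bfL_\bullet(X)$. The structure maps and the functors $\wh\bfL_\bullet(X)\to\wh\bfE_\bullet(X)\to\wh\bfK_\bullet$ are equivariant.
\end{proposition}

\begin{proof}
We first express the sets $H_X(w)$ in terms of the operad. A finite cover of the complement of $w$ is a functor $Z\colon\Pi(w)\to\Fin$ to finite sets, or equivalently a continuous functor on $\wh\Pi(w)$. For a groupoid mapping to $\Pi(w)$, call the connected components of the restricted cover its \emph{orbits}. The ends of the cover over a leaf $i$ are the orbits of $\Pi(i)$. An element $x\in H_X(w)$ is thus an isomorphism class of functors $Z$, with a trivialization on the circle at infinity and a choice of marked ends and pairs of ends.

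For $\sigma\in\GT$, put $\sigma Z=Z\circ\sigma^{-1}$. Since $\sigma$ fixes objects and commutes with the functors \eqref{eq:inout}, the covers $Z$ and $\sigma Z$ have the same orbits for $\Pi(w)$ and for all $\Pi(v)$ and $\Pi(u_j)$. The maps between these sets of orbits also agree. So the trivialization, marked points and nodes of $x$ make sense for $\sigma Z$. This defines $\sigma x$. We check four properties.

(a) \emph{The type of $\sigma x$ is that of $x$.} The irreducible components are the orbits of $\Pi(w)$. Their degrees and local degrees are given by the sizes of orbits, and their genera follow by Riemann--Hurwitz. The same leaves are special for $x$ and $\sigma x$. Hence $\sigma x\in H_X(w)$, and we have a continuous action on this finite set.

(b) \emph{The action commutes with collisions.} Let $w=v\circ(u_j)$, and let $U$ consist of discs around the clusters $u_j$. The pieces over the $j$-th disc are the orbits of $\Pi(u_j)$, joined along nonpermanent nodes. Their boundary circles are the orbits of the circle at infinity of $u_j$, and their genera again follow by Riemann--Hurwitz. So $x$ and $\sigma x$ have the same kinds of pieces. The cover $x_U$ is given by the restriction of $Z$ to $\Pi(v)$, with marked points and nodes read off from the pieces. Hence $(\sigma x)_U=\sigma(x_U)$. By the argument for (a), the system $U$ is adapted to $x$ if and only if it is adapted to $\sigma x$.

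(c) \emph{For $\gamma\colon w\to w'$ in $\hPaB$, we have $\sigma(\gamma_*x)=(\sigma\gamma)_*(\sigma x)$.} To transport a cover along $\gamma$, lift $\gamma$ to a braid with an extra strand $*$, which runs either alongside a strand $i$ or outside all strands. Conjugation by these lifts identifies the full subgroupoids of $\wh\Pi(w)$ and $\wh\Pi(w')$ on the base points next to a leaf or at infinity. It matches their small circles and their circles at infinity. This is the usual parallel transport if $\gamma$ is discrete, and it is continuous in $\gamma$. The lifts are operadic composites of $\gamma$ with identities, so $\sigma$ takes them to the corresponding lifts of $\sigma\gamma$. This gives the formula.

(d) \emph{The action commutes with structure maps.} Such a map changes labels, forgets marked points or nodes, and discards orbits of $\Pi(w)$. It then deletes the leaves that are no longer special. The remaining cover is trivial around such a leaf $i$, so it descends along $\Pi(w)\to\Pi(w\setminus i)$, uniquely up to unique isomorphism. Each of these steps commutes with $\sigma$.

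The groupoid $\bfE_k(X)$ is a finite covering of finitely many components of $\bfK_k$, so $\wh\bfE_k(X)$ is the corresponding covering of $\wh\bfK_k$. Let $\sigma$ act by $(\kappa,x)\mapsto(\kappa,\sigma x)$ on objects and by $\gamma\mapsto\sigma\gamma$ on morphisms. This is well defined by (a)--(c), simplicial by (b), and natural by (d).

A morphism of $\wh\bfL_k(X)$ is a morphism $\gamma$ of $\wh\bfE_k(X)$ together with elements $n_\nu\in\wh\ZZ$. We put
\[
\sigma(\gamma,(n_\nu))=(\sigma\gamma,(\lambda(\sigma)n_\nu)),
\]
using the identification of the nodes of $x$ and $\sigma x$. This commutes with $d_0$ by \eqref{eq:link}. It commutes with the other operators and the structure maps, since these only keep entries, discard entries or insert zeros.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, except for item (4)]
Apply $R$ to each summand of $X_k(G)$, and $R^{\log}$ to each summand of $X^\ur_k(G)$. Take coproducts in profinite spaces, and then the diagonal. By Proposition~\ref{prop:action}, we obtain a natural transformation
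\[
|R^{\log}(X^\ur_\bullet(G))|\longrightarrow|R(X_\bullet(G))|
\]
of functors from $\Gr$ to profinite spaces with an action of $\GT$. By \eqref{eq:R} and Theorem~\ref{thm:resolution}, the underlying transformation is equivalent to $\Surf^\wedge\to\Mb^\wedge$. This is the required action.

(1) Let $G$ have one vertex of genus $g$, with $n$ legs and no edges. Then $|R(X^\circ_\bullet(G))|$ is a model for $\M_{g,n}^\wedge$ with an action of $\GT$. The inclusions $X^{\tan}_\bullet\subseteq X^\circ_\bullet\subseteq X_\bullet$ consist of structure maps. So does the map that forgets a leg on $X^\circ_\bullet$, since this preserves largeness. On $X^{\tan}_\bullet$ there are no inner nodes, so there $R=R^{\log}$. Its inclusion into $X^\ur_\bullet$ therefore induces an equivariant equivalence $(\Mt_{g,n})^\wedge\simeq\Surf^\wedge_{g,n}$.

(2) In each case the group $H_i(-;\ZZ/m)$ is finite. It is therefore generated by classes supported on a simplicial subobject of the resolution that has finitely many summands in each degree. Dually, $H^i(-;\ZZ/m)$ embeds equivariantly in the cohomology of this subobject. Applying $R$ to the subobject and taking the diagonal gives a simplicial profinite set with a continuous action. Every continuous cochain on it has an open stabilizer.

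(3) Take $g=0$, a set $A$ with at least $5(n-2)$ elements, and $a\in A$. Consider the locus in $X(G;A,A)$ where $C$ is smooth and $q(a)$ is the only pole of $f$. There $f$ is an isomorphism $C\cong\PP^1$, so this locus is the space of configurations in $\CC$ of the legs and of $A\setminus\{a\}$. It gives a component of $\bfE_0$ isomorphic to $\PaB(n+|A|-1)$. All covers occurring in it are trivial, so $\GT$ acts on its completion in the defining way. The map from this configuration space to $\M_{0,n}$ is surjective on fundamental groups. Hence the outer action on $\wh\Gamma_{0,n}$ is the one induced from the pure braid groups. For $n=4$, this is the usual faithful outer action on the free profinite group of rank two.
\end{proof}


\section{Comparison to the Galois action}\label{sec:galois}

Hurwitz varieties and structure maps are defined over $\QQ$. The group $\Gal$ therefore acts on $\Et(X)$. It also acts on $R(X)$, through Ihara's embedding $\tau\mapsto\sigma_\tau$ into $\GT$.

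\begin{theorem}\label{thm:galois}
The equivalence $\Et(X)\simeq X^\wedge\simeq R(X)$ is $\Gal$-equivariant, naturally in the Hurwitz variety $X$.
\end{theorem}

We will recover both sides from an ordinary category of sheaves, where equivariance can be checked on stalks.

The special values of a point form the support of a divisor on the affine line. This divisor is the sum of the discriminant of $\widetilde C\to\PP^1$ and the images of the legs, so it varies algebraically. The locus $X^{(n)}$ of points with exactly $n$ special values is therefore locally closed and defined over $\QQ$. By Lemma~\ref{lem:local}, it is a finite \'etale cover of the variety of unordered configurations of $n$ points. The fundamental groupoid of $\coprod_nX^{(n)}$ is equivalent to $\bfE_0(X)$.

Let $\Cons(X)$ be the category of \'etale sheaves of sets on $X_{\overline\QQ}$ that are finite and locally constant on each $X^{(n)}$. By the comparison theorem \cite[XI and XVI.4]{SGA}, we may equally use sheaves on $X(\CC)$. Structure maps take connected components of strata into strata, so $\Cons(X)$ is functorial in $X$.

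Let $\cP(X)$ be the category of functors $F\colon\bfE_0(X)\to\Fin$ equipped with maps $F(d_0\eta)\to F(d_1\eta)$. These maps must be natural in $\eta\in\bfE_1(X)$, be identities for degenerate $\eta$, and satisfy the composition law given by $\bfE_2(X)$. Since the sets are finite, we may replace $\bfE_\bullet$ by $\wh\bfE_\bullet$ here, so $\GT$ acts on $\cP(X)$.

Both categories are pretoposes. For a small pretopos $\cP$, let $\sh(\cP)$ be the profinite homotopy type of its coherent topos. This is contravariantly functorial in exact functors, and natural transformations induce homotopies. It takes filtered colimits to limits, because finite covers and cohomology with finite coefficients commute with cofiltered limits of coherent toposes \cite[VI.8]{SGA}.

Given $F\in\cP(X)$, evaluation at the first vertex $(U_0,x)$ defines a finite local system on each $\wh\bfE_k(X)$. Together these form a sheaf on the simplicial profinite groupoid $\wh\bfE_\bullet(X)$. This construction is exact in $F$, so it gives a map $R(X)\to\sh(\cP(X))$, which is natural and $\GT$-equivariant.

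\begin{lemma}\label{lem:shape}
The map $R(X)\to\sh(\cP(X))$ is an equivalence.
\end{lemma}

\begin{proof}
We have $\wh\bfE_k=\wh\bfE_1\times_{\wh\bfE_0}\wh\bfE_{k-1}$, where $d_0\colon\wh\bfE_1\to\wh\bfE_0$ is a fibration of groupoids. So $\wh\bfE_\bullet$ satisfies the Segal condition. The functor $\wh\bfE_1\to\wh\bfE_0\times\wh\bfE_0$ is faithful, since the braid inside each disc can be recovered from the cabled braid by deleting strands. Its homotopy fibres are therefore profinite sets. The invertible arrows are those along which the number of discs does not drop, and these are the degenerate ones.

It follows that $\wh\bfE_\bullet$ is levelwise equivalent to the classifying diagram \cite{Rez} of a category $\bfC$ with finitely many objects, profinite sets of morphisms and continuous composition. Thus $R(X)\simeq N\bfC$, and $\cP(X)$ is the category of continuous presheaves of finite sets on $\bfC$.

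The morphisms of $\bfC$, with a zero adjoined, form a compact totally disconnected semigroup. Such a semigroup is profinite \cite{Num}, so $\bfC$ is the limit of its finite quotient categories $Q$ with the same objects. Hence $\cP(X)$ is the filtered colimit of the categories $\Fun(Q^{op},\Fin)$. The coherent topos of $\Fun(Q^{op},\Fin)$ is the presheaf topos of $Q$, whose homotopy type is $NQ$. Our map is thereby identified with the isomorphism $N\bfC\to\lim_QNQ$.
\end{proof}

The first part of the next lemma is a case of MacPherson's description of constructible sheaves by exit paths; see \cite{Tre}.

\begin{lemma}\label{lem:cons}
Taking stalks gives a natural equivalence $\Cons(X)\simeq\cP(X)$. The resulting composite
\[
X^\wedge\longrightarrow\Et(X)\longrightarrow\sh(\Cons(X))\simeq\sh(\cP(X))\simeq R(X)
\]
is naturally homotopic to the equivalence \eqref{eq:R}.
\end{lemma}

\begin{proof}
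Let $F\in\Cons(X)$. Its restrictions to the strata define a functor on $\bfE_0(X)$. The contraction of Lemma~\ref{lem:local} preserves strata for $u>0$, and it shrinks $W(U,x)$ through a neighbourhood basis. So $F(W(U,x))\to F_x$ is bijective. This gives generization maps $F_{y_U}\to F_y$ for all $U$ adapted to $y$, and hence an object of $\cP(X)$.

Conversely, an object of $\cP(X)$ gives a set $F_y$ for every $y$, and maps $F_{y_U}\to F_y$. An element of $F_x$ thus defines a section of $\coprod_yF_y\to X$ over each $W(U,x)$. By the composition law, the images of these sections form a basis for the topology of an \'etale space. By naturality, this space restricts to the given local systems on the strata. The two constructions are inverse to each other.

For the last statement, use the simplicial space $Y_\bullet$ from the proof of Theorem~\ref{thm:model}. A constructible sheaf $F$ gives two sheaves on it, with stalks $F_{y_{U_0}}$ and $F_y$ at $(y,U_\bullet)$. The first construction induces the map $|Y_\bullet|\to R(X)\to\sh(\cP(X))$. The second induces $|Y_\bullet|\to X\to\sh(\Cons(X))$. Generization is a natural transformation between the two, compatible with structure maps. It gives the required homotopy.
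\end{proof}

We now recall how $\Gal$ acts on braids. Let $\Omega$ be the algebraic closure of $\QQ(\varepsilon)$ in the field of Puiseux series over $\overline\QQ$, with $\Gal$ acting on coefficients. Evaluation at small real $\varepsilon>0$ turns an $\Omega$-point of a variety into a germ of a path of complex points, and it identifies the corresponding stalks of a constructible sheaf.

Call a configuration of points in $\QQ(\varepsilon)$ \emph{normalized} if all its differences have leading coefficient $\pm1$. The signs and orders of vanishing of the differences determine a planar binary tree, and every tree occurs. An element $\tau\in\Gal$ acts on the \'etale paths between normalized configurations as $\sigma_\tau$ acts on $\hPaB$; see \cite[\S4]{Dri}, \cite{Iha} and \cite{IM}.

Here the choice of a normalized configuration for a given tree is immaterial. By Abhyankar's lemma, near the boundary point given by the tree, every cover is dominated by one that extracts roots of differences and their ratios. The positive roots of a rational series with leading coefficient $1$ are fixed by $\Gal$. So the real path between two choices is Galois invariant.

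\begin{lemma}\label{lem:equivariant}
The equivalence $\Cons(X)\simeq\cP(X)$ is $\Gal$-equivariant, naturally in $X$.
\end{lemma}

\begin{proof}
Let $z$ be a normalized configuration with tree $w$. Then $H_X(w)$ is the set of $\Omega$-points of $X$ with special values $z$. The complement of $z$ in the affine line over $\Omega$ is a fibre of the map of configuration varieties that forgets a point. If we choose the orders of vanishing in $z$ to be even, then every object of $\Pi(w)$ is represented by a normalized configuration in this fibre. So $\tau$ acts on its fundamental groupoid $\wh\Pi(w)$ as $\sigma_\tau$, and it takes a cover with monodromy $Z$ to one with monodromy $Z\circ\sigma_\tau^{-1}$. Labels, marked points and nodes are carried along. This shows that $\tau x=\sigma_\tau x$ for $x\in H_X(w)$.

Let ${}^\tau F$ be the conjugate of $F\in\Cons(X)$. Conjugation gives bijections
\[
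F_x\cong({}^\tau F)_{\sigma_\tau x},
\]
which are multiplicative in $\tau$. They do not depend on the choice of $z$. They are natural in $X$, since a subconfiguration of a normalized configuration is normalized. They intertwine transport along $\gamma$ with transport along $\sigma_\tau\gamma$, since the strata are finite \'etale over configuration varieties.

It remains to see that they commute with generization. Let $w=v\circ(u_j)$ and $x\in H_X(w)$ define an object of $\bfE_1(X)$. Let $z(s)$ be obtained from $z$ by shrinking each cluster towards its leftmost point by the factor $s$. Then $z(0)$ is normalized with tree $v$, and $z(\varepsilon^N)$ is normalized with tree $w$ for all $N\geq0$.

The path $x(s)$ in $X$ over $z(s)$ is algebraic. Near $s=0$, it is given by power series over $\Omega$ in a root of $s$, and $x(0)$ is the result of the collision. An element of $F_{x(0)}$ is represented by a section of $F$ on an \'etale neighbourhood of $x(0)$, to which the series lift uniquely. The lifted series are algebraic, so they converge at $s=\varepsilon^N$ for large $N$. This holds both $\varepsilon$-adically and numerically for small $\varepsilon>0$. The generization of our element is therefore obtained by substituting $s=\varepsilon^N$ and evaluating the section at the resulting point. This substitution commutes with the action of $\tau$ on coefficients.
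\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:galois}]
In the zigzag
\[
\Et(X)\longrightarrow\sh(\Cons(X))\simeq\sh(\cP(X))\longleftarrow R(X),
\]
the outer maps are natural and equivariant by construction, and the middle one by Lemma~\ref{lem:equivariant}. By Lemmas~\ref{lem:shape} and~\ref{lem:cons}, the zigzag consists of equivalences and represents the equivalence in the statement.
\end{proof}

\begin{proof}[Proof of item (4) of Theorem~\ref{thm:main}]
The augmentation $X_\bullet(G)\to\Mb(G)$ is defined over $\QQ$ and natural in $G$. Applying $\Et$ to each summand gives a natural $\Gal$-equivariant map $|\Et(X_\bullet(G))|\to\Et(\Mb(G))$. It is an equivalence by Theorem~\ref{thm:resolution} and the comparison theorem. By Theorem~\ref{thm:galois}, its source is naturally and equivariantly equivalent to $|R(X_\bullet(G))|$. The same argument applies to $X^\circ_\bullet(G)\to\M(G)$ and to $X^{\tan}_\bullet(G)\to\Mt(G)$.
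\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part (a) follows from items (2) and (4) of Theorem~\ref{thm:main}, by taking the limit over the coefficients $\ZZ/\ell^k$.

For (b), the space $(B\Gamma')^\wedge$ is the finite cover of $\M_{g,n}^\wedge$ that corresponds to the closure of $\Gamma'$, and likewise for $\Gamma''$. The given self-equivalence of $\M_{g,n}^\wedge$ therefore lifts to an equivalence between these covers. The integral homology groups of $\Gamma'$ and $\Gamma''$ are finitely generated, so they are determined by the cohomology with coefficients in all $\ZZ/m$.
\end{proof}


\end{document}
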